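\documentclass{amsart}

\usepackage{amsfonts, amsmath, amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\bdy}{\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Normal fibers and normal generators of mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A mapping class of a closed surface is a normal generator if its conjugates generate the mapping class group. We show that a mapping class in genus $g$ is a normal generator whenever its mapping torus has a triangulation with fewer than $g/12$ tetrahedra. It follows that all but finitely many fibrations of a closed hyperbolic $3$--manifold have a normal generator as monodromy, as conjectured by Baik, Kin, Shin and Wu. The method also shows that a pseudo-Anosov element of a proper normal subgroup has a mapping torus of volume at least a constant times $g$, and has asymptotic translation length at least $1/(3012g)$ on the curve complex. The last statement answers a question of the same authors. All three bounds have the best possible order in $g$.
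\end{abstract}

\maketitle

\section{Introduction}
In this paper we obtain algebraic information about the monodromy of a surface bundle from a triangulation of its total space. Our argument shares two features with the construction of Jaco and Rubinstein \cite{jr-annular, jr-0eff} for crushing a triangulation along a normal surface and inflating it again. The first is that, however large a normal surface may be, its complement is made of product cells together with a number of other cells that is bounded in terms of the triangulation. The second is that one can keep control of a surface through a \emph{frame}, a spine in its $1$--skeleton. When the surface is a fiber, crossing the product cells carries out the monodromy. We choose the frame to suit this motion, and it then supplies a pair of curves which show that the monodromy normally generates the mapping class group.

Lanier and Margalit \cite{lm} proved that, in genus at least $3$, a pseudo-Anosov mapping class with stretch factor at most $\sqrt2$ is a normal generator. This applies to fibrations of large genus that lie well inside a fibered cone, but it gives no control near the boundary of the cone. Baik, Kin, Shin and Wu \cite{bksw} conjectured, following a question of Margalit, that all but finitely many primitive classes in a fibered cone of a closed hyperbolic $3$--manifold have normally generating monodromy. They proved this for the classes in any fixed rational plane, and so for first Betti number two. Earlier, Schleimer \cite{sch} had used normal surfaces to show that for all but finitely many fibrations of a given manifold some curve is disjoint from its image. That property alone does not give normal generation, since many elements of the Torelli group have it.

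It is also asked in \cite{bksw} whether the theorem of Lanier and Margalit has an analogue for the curve complex. Is there a constant $C>0$ such that every pseudo-Anosov element of every proper normal subgroup has asymptotic translation length at least $C/g$? In the whole group the least translation length has order $1/g^2$, by Gadre and Tsai \cite{gt}. In the Torelli group it has order $1/g$, by Baik and Shin \cite{bs}. Baik, Kim and Wu \cite{bkw} found elements outside the Torelli group that do not normally generate and have translation length at most a constant times $1/g$. As far as we know, both the conjecture and the question have remained open. We prove the first and answer the second affirmatively.

Section 2 fixes our conventions and puts the fiber in normal form. Section 3 has the two tools: Lemma \ref{frame}, which finds dual pairs of curves from an ordering of the edges of a graph in a surface, and a description of the product region of a normal fiber. The main result is in Section 4.

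\vspace{.125in}
\noindent{\bf Theorem \ref{main}.} \emph{Suppose $f$ is a mapping class of a closed orientable surface of genus $g\ge3$. If the mapping torus $M_f$ has a triangulation with $t$ tetrahedra and $g>12t$, then $f$ is a normal generator. The same is true if $M_f$ is a Dehn filling of an irreducible manifold having a triangulation with $t$ tetrahedra and $g>24t$.}
\vspace{.125in}

The conjecture follows as Corollary \ref{cone}, and a bound in terms of hyperbolic volume as Corollary \ref{volume}. In Section 5 we apply Lemma \ref{frame} to an invariant train track in place of a normal fiber.

\vspace{.125in}
\noindent{\bf Theorem \ref{curve-complex}.} \emph{Suppose $f$ is a pseudo-Anosov mapping class of a closed orientable surface of genus $g\ge3$. If $\ell_\C(f)<1/(3012g)$, then $f$ is a normal generator.}
\vspace{.125in}

\noindent We have not tried to optimize the constants.

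\section{Triangulations and normal fibers}
Throughout, $S$ is a closed, connected, oriented surface of genus $g\ge 3$ and $\Mod(S)$ is its mapping class group. An element is a \emph{normal generator} if it lies in no proper normal subgroup. We use the same letter for a homeomorphism and its mapping class. The geometric intersection number of simple closed curves $c$ and $d$ is written $i(c,d)$, and $T_c$ is the Dehn twist about $c$.

The mapping torus of $f$ is
$$M_f=S\times[0,1]\,/\,(x,1)\sim(f(x),0).$$
It is irreducible, and the fiber $S=S\times\{0\}$ is incompressible in it. The \emph{positive side} of the fiber is the side facing $S\times(0,\ve)$. Thus, when $M_f$ is cut open along the fiber, the positive side becomes $S\times\{0\}$ and the negative side becomes $S\times\{1\}$.

Triangulations are understood as in \cite{jr-0eff}: the simplices need not be embedded, although their interiors are. A triangulation with $t$ tetrahedra has at most $4t$ faces, and it has exactly $2t$ if the manifold is closed.

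\subsection{Normal fibers}
Let $X$ be a compact orientable $3$--manifold whose boundary is a union of tori, possibly empty. We say $M_f$ is a \emph{Dehn filling} of $X$ if it is obtained by attaching a solid torus to each component of $\bdy X$. In particular, $M_f$ is a Dehn filling of itself. Given a triangulation $\T$ of $X$, we call the fiber \emph{normal} if it meets the solid tori in meridian disks, possibly none, and meets $X$ in a normal surface.

\begin{lem}\label{normalize}
Suppose $M_f$ is a Dehn filling of an irreducible manifold $X$ and $\T$ is a triangulation of $X$. Then the fiber is isotopic to a normal fiber.
\end{lem}

\begin{proof}
Isotope $S$ to meet the solid tori in as few meridian disks as possible, and let $S_0=S\cap X$. This is a connected surface of genus $g$.

Suppose $D$ is a compressing disk for $S_0$ in $X$. Then $\bdy D$ bounds a disk $D'$ in $S$, and $D'$ contains at least one of the meridian disks. Since $M_f$ is irreducible, exchanging $D'$ for $D$ is the result of an isotopy. It lowers the number of meridian disks, which is a contradiction. So $S_0$ is incompressible.

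In an irreducible manifold bounded by tori, a connected two-sided incompressible surface that is $\bdy$--compressible is a boundary-parallel annulus. Hence $S_0$ is $\bdy$--incompressible. Also, $X$ is not a solid torus, because $\pi_1(M_f)$ is not cyclic, and therefore $X$ is $\bdy$--irreducible. By Haken's normalization procedure (see \cite[Chapter 3]{mat}), $S_0$ is isotopic in $X$ to a normal surface. The isotopy extends over the solid tori.
\end{proof}

A normal fiber contains the graph $\Gamma=S\cap\T^{(2)}$, whose edges are the normal arcs and whose vertices are the points of $S\cap\T^{(1)}$. The components of $S\setminus\Gamma$ are the interiors of the normal disks and of the meridian disks. We call a graph in $S$ \emph{cellular} if, like this one, it has only open disks as complementary components. These disks are its \emph{regions}.

\section{Basics of frames and product regions}

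\subsection{Frames in ordered graphs}
Let $\Gamma$ be a cellular graph in $S$. We regard a set of edges as a $1$--chain with coefficients in $\Z/2$. Let $Z_1$ be the space of cycles and $B_1\subset Z_1$ the space spanned by the boundaries of the regions. Then $Z_1/B_1=H_1(S;\Z/2)$ has dimension $2g$.

Suppose the edges are linearly ordered, so that every nonzero chain has a \emph{last edge}. By Gaussian elimination, the number of edges that occur as last edges of elements of a subspace is the dimension of that subspace. The edges that are not last edges of elements of $B_1$ form a spine of $S$, and pruning it gives a frame in the sense of \cite{jr-annular}. So an ordering selects a frame. The next lemma produces curves dual to edges of this frame. The linear algebra is that of the tree--cotree decomposition \cite{epp} and of the pairing in persistent homology \cite{elz}.

\begin{lem}\label{frame}
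Suppose $\Gamma$ is a cellular graph in $S$ with a linear order on its edges, and $E$ is any set of edges. Then there are at least $2g-\abs{E}$ edges $e$ for which there are simple closed curves $c_e$ and $d_e$ such that
\begin{enumerate}
\item[(i)] $c_e$ lies in $\Gamma$, contains no edge of $E$, and has $e$ as its last edge; and
\item[(ii)] $d_e$ crosses $e$ exactly once and is disjoint from every edge before $e$.
\end{enumerate}
Furthermore, $i(c_e,d_e)=1$, and the classes of the curves $c_e$ are linearly independent in $H_1(S;\Z/2)$.
\end{lem}

\begin{proof}
Let $Z_1'$ be the space of cycles containing no edge of $E$. Its codimension in $Z_1$ is at most $\abs{E}$. So there are at least
$$\dim Z_1'-\dim B_1\ \ge\ 2g-\abs{E}$$
edges that are the last edge of an element of $Z_1'$ but of no element of $B_1$. Let $e$ be one of them.

Take a cycle in $Z_1'$ with last edge $e$ and write it as a union of simple closed curves having no edges in common. Let $c_e$ be the one containing $e$. It satisfies (i).

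Let $\Gamma_e$ be the union of the closed edges up to and including $e$. Suppose the two sides of $e$ lie in different components of $S\setminus\Gamma_e$. Add up the regions of $\Gamma$ lying in one of these two components. The boundary of the sum is contained in $\Gamma_e$ and contains $e$. It is then an element of $B_1$ with last edge $e$, contrary to the choice of $e$. Hence both sides of $e$ lie in one component of $S\setminus\Gamma_e$, and a short arc across $e$ can be closed up in that component to a simple closed curve $d_e$. It satisfies (ii).

The curves $c_e$ and $d_e$ cross in a single point, and $c_{e'}$ is disjoint from $d_e$ whenever $e'$ comes before $e$. The matrix of mod $2$ intersection numbers is therefore triangular with ones on the diagonal, which gives the independence.
\end{proof}

\subsection{The product region of a normal fiber}
Now let $S$ be a normal fiber with respect to a triangulation $\T$ having $t$ tetrahedra, and let $\Gamma=S\cap\T^{(2)}$. In a face of $\T$, the normal arcs that cut off a given corner form a \emph{stack}. Two consecutive arcs of a stack cobound a \emph{trapezoid}, whose interior misses $S$ and whose other two sides are segments of edges of $\T$. These trapezoids belong to the combinatorial product of \cite{jr-annular}, where they are crushed to edges. We shall instead push the arcs of $\Gamma$ across them.

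\begin{defn}
The \emph{depth} of an edge $e$ of $\Gamma$ is the number of arcs of its stack that lie on its positive side. An edge of depth zero is \emph{exposed}. If $e$ is not exposed, let $e^+$ be the next arc of the stack on the positive side of $e$. We call $e$ \emph{crossing} if the trapezoid between $e$ and $e^+$ lies on the negative side of $e^+$, and \emph{folding} if it lies on the positive side of $e^+$.
\end{defn}

In the cut-open manifold $S\times[0,1]$, the trapezoid of a crossing edge runs from $S\times\{0\}$ to $S\times\{1\}$. The trapezoid of a folding edge has both of its normal arcs in $S\times\{0\}$.

\begin{lem}\label{stacks}
With this notation:
\begin{enumerate}
\item[(i)] There are at most $24t$ exposed edges, and at most $12t$ if $\T$ triangulates $M_f$ itself.
\item[(ii)] If $e$ is crossing, then the depth of $e^+$ is one less than that of $e$.
\item[(iii)] A connected subgraph of $\Gamma$ without exposed edges consists entirely of crossing edges or entirely of folding edges.
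\item[(iv)] If $c$ is a simple closed curve of crossing edges, then the edges $e^+$, for $e$ in $c$, form a closed path that is homotopic in $S$ to $f(c)$.
\end{enumerate}
\end{lem}

\begin{proof}
Each face has at most three stacks, and only the two end arcs of a stack can be exposed. This gives (i). If $e$ is crossing, then the positive sides of $e$ and $e^+$ point the same way along their stack. This gives (ii).

Let $v$ be a vertex of an edge $e$ that is not exposed. The corresponding vertex of $e^+$ is the next point $v^+$ of $S$ along the edge of $\T$ through $v$, on the positive side of $v$. The point $v^+$ and the segment from $v$ to $v^+$ depend only on $v$. The edge $e$ is crossing exactly when this segment arrives at $v^+$ on the negative side of $S$. So two unexposed edges at $v$ are of the same kind, which proves (iii).

We have also shown that the trapezoids of two unexposed edges at $v$ have that segment as a common side. So in (iv) the trapezoids along $c$ fit together to give a homotopy in $S\times[0,1]$ from $c\times\{0\}$ to a loop $c'\times\{1\}$. Projection to $S$ shows that $c'$ is homotopic to $c$. In $M_f$ the loop $c'\times\{1\}$ is identified with the loop $f(c')$ in the fiber, and this is the path formed by the edges $e^+$.
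\end{proof}

There may be many folding edges, but they cannot account for more than half of the homology of the fiber.

\begin{lem}\label{folding}
The cycles made of folding edges span a subspace of $H_1(S;\Z/2)$ of dimension at most $g$.
\end{lem}

\begin{proof}
Let $\Phi$ be the union of the folding edges. If $e$ is folding, then so is $e^+$, and $(e^+)^+=e$. Thus $e\mapsto e^+$ and $v\mapsto v^+$ define a free involution $\sigma$ of the graph $\Phi$. The trapezoids of the folding edges form an interval bundle over $\Phi/\sigma$. This bundle is embedded in $S\times[0,1)$ and meets $S\times\{0\}$ in $\Phi$.

We claim that $\sigma$ preserves no component of $\Phi$. If it preserved a component $P$, then $P\to P/\sigma$ would be a connected double cover, and some simple closed curve in $P/\sigma$ would fail to lift to a closed curve. The trapezoids over this curve would form a M\"obius band properly embedded in $S\times[0,1)$. Such a band is one-sided, so some loop in $S\times(0,1)$ meets it transversely in one point. But this loop is homotopic in $S\times(0,1]$ to a loop in $S\times\{1\}$, which misses the band. This contradicts the invariance of the mod $2$ intersection number.

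Hence $\Phi$ is the disjoint union of a subgraph $A$ and its image $\sigma(A)$. The trapezoids show that a cycle $z$ in $A$ is homologous to $\sigma(z)$ in $S\times[0,1]$, and so in $S$. It follows that the cycles in $\Phi$, the cycles in $A$, and the cycles in $\sigma(A)$ all span the same subspace of $H_1(S;\Z/2)$. Since $A$ and $\sigma(A)$ are disjoint, the intersection form vanishes on this subspace. The form is nondegenerate on $H_1(S;\Z/2)$, so the subspace has dimension at most $g$.
\end{proof}

\section{Normal generators}
The following lemma is a form of the well-suited curve criterion of Lanier and Margalit \cite{lm}. We include its short proof.

\begin{lem}\label{criterion}
Suppose $f\in\Mod(S)$ and there are simple closed curves $c$ and $d$ with $i(c,d)=1$ and $i(f(c),d)=0$. Then $f$ is a normal generator.
\end{lem}

\begin{proof}
Let $Q$ be the quotient of $\Mod(S)$ by the normal closure of $f$. Since $T_{f(c)}=fT_cf^{-1}$, we have $T_c=T_{f(c)}$ in $Q$. The twists $T_{f(c)}$ and $T_d$ commute, so $T_c$ and $T_d$ commute in $Q$. The braid relation $T_cT_dT_c=T_dT_cT_d$ now gives $T_c=T_d$ in $Q$.

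Any pair of curves meeting once is the image of $(c,d)$ under a mapping class, so the twists about any such pair are equal in $Q$. The group $\Mod(S)$ is generated by the twists about the Lickorish curves, and any two of these curves are joined by a chain of them in which consecutive curves meet once \cite[Chapter 4]{fm}. Hence $Q$ is cyclic. For $g\ge3$ the group $\Mod(S)$ is perfect \cite{pow}, so $Q$ is trivial.
\end{proof}

\begin{thm}\label{main}
Suppose $f$ is a mapping class of a closed orientable surface of genus $g\ge3$. If the mapping torus $M_f$ has a triangulation with $t$ tetrahedra and $g>12t$, then $f$ is a normal generator. The same is true if $M_f$ is a Dehn filling of an irreducible manifold having a triangulation with $t$ tetrahedra and $g>24t$.
\end{thm}

\noindent(Outline of Proof). We order the normal arcs of the fiber so that the monodromy moves each crossing edge to an earlier edge. Lemma \ref{frame} gives a curve $c$ that uses no edge after some edge $e$, and a dual curve $d$ that meets no edge before $e$. If $c$ is made of crossing edges, then the monodromy moves it to edges strictly before $e$, and so off $d$. The bounds on the exposed and folding edges ensure that such a $c$ exists.

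\begin{proof}
By Lemma \ref{normalize} we may assume the fiber is normal. Let $\Gamma$ be its graph of normal arcs and $E$ the set of exposed edges. Under either hypothesis, Lemma \ref{stacks}(i) gives $\abs{E}<g$.

Order the edges of $\Gamma$ as follows. The exposed and folding edges come first, in any order. The crossing edges come next, in order of nondecreasing depth. If $e$ is crossing, then $e^+$ comes before $e$: either $e^+$ is not crossing, or it is crossing and has smaller depth by Lemma \ref{stacks}(ii).

Lemma \ref{frame} provides at least $2g-\abs{E}>g$ pairs $(c_e,d_e)$, where the curves $c_e$ have no exposed edges and are independent in $H_1(S;\Z/2)$. By Lemma \ref{stacks}(iii), each $c_e$ is made entirely of crossing edges or entirely of folding edges. By Lemma \ref{folding}, at most $g$ of them are made of folding edges. So we can choose $e$ for which $c_e$ is made of crossing edges.

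By Lemma \ref{stacks}(iv), $f(c_e)$ is homotopic to the closed path formed by the edges $a^+$, where $a$ runs over the edges of $c_e$. Each $a^+$ comes before $a$, and no $a$ comes after $e$. So this path uses only edges before $e$, and it is therefore disjoint from $d_e$. Thus $i(f(c_e),d_e)=0$, while $i(c_e,d_e)=1$. Lemma \ref{criterion} completes the proof.
\end{proof}

The linear dependence on $t$ cannot be improved. The identity is not a normal generator, and its mapping torus $S\times S^1$ has a triangulation in which the number of tetrahedra is at most a constant times $g$.

We now obtain the conjecture of \cite{bksw}, for all the fibered cones of a manifold at once.

\begin{cor}\label{cone}
Suppose $M$ is a closed, orientable, hyperbolic $3$--manifold. For all but finitely many primitive fibered classes in $H^1(M;\Z)$, the monodromy is a normal generator of the mapping class group of the fiber.
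\end{cor}

\begin{proof}
Fix a triangulation of $M$, say with $t$ tetrahedra. The fiber of a primitive fibered class is connected, and if its genus is $g$, then the class has Thurston norm $2g-2$. Since $M$ is hyperbolic, the Thurston norm is a genuine norm \cite{thu-norm}. So only finitely many of these classes have $g\le12t$, and Theorem \ref{main} applies to all the others.
\end{proof}

The second statement of Theorem \ref{main} lets us replace the number of tetrahedra by the volume.

\begin{cor}\label{volume}
There is a universal constant $\ve>0$ with the following property. If $f$ is a pseudo-Anosov mapping class in genus $g\ge3$ and $\vol(M_f)<\ve g$, then $f$ is a normal generator.
\end{cor}

\begin{proof}
We use a theorem of J{\o}rgensen and Thurston, of which a detailed proof is given in \cite{kr}. There is a universal constant $K$ such that every closed orientable hyperbolic $3$--manifold $M$ contains a link of closed geodesics, possibly empty, whose exterior $X$ has a triangulation with at most $K\vol(M)$ tetrahedra. A sphere in $X$ bounds a ball in $M$, and this ball contains no closed geodesic, so $X$ is irreducible. Apply this to $M=M_f$ and take $\ve=1/(24K)$. The conclusion then follows from Theorem \ref{main}.
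\end{proof}

Kojima and McShane \cite{km} showed that $\vol(M_f)\le3\pi(2g-2)\log\lambda(f)$, where $\lambda(f)$ is the stretch factor. So Corollary \ref{volume} implies that a pseudo-Anosov class with stretch factor below a universal constant greater than $1$ is a normal generator, although we do not recover the constant $\sqrt2$ of \cite{lm}. The same inequality shows that the order of $g$ in Corollary \ref{volume} is sharp, because in every genus the Torelli group contains pseudo-Anosov elements whose stretch factors are bounded independently of $g$ \cite{flm}.

\section{Translation lengths in the curve complex}
The curve complex of $S$ has a vertex for each isotopy class of essential simple closed curves, and an edge of length one for each pair of distinct classes having disjoint representatives. The \emph{asymptotic translation length} of $f$ is
$$\ell_\C(f)=\lim_{n\to\infty}\frac{d_\C(a,f^n(a))}{n},$$
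which does not depend on the vertex $a$.

A directed graph, in which loops are allowed, is \emph{primitive} if it is strongly connected and the lengths of its directed cycles have greatest common divisor $1$. A \emph{feedback set} is a set of vertices that meets every directed cycle. Feedback sets will play the part that the exposed edges played in Section 4.

We need the train track of Bestvina and Handel \cite{bh} and the estimate that Gadre and Tsai derive from it. Part (iii) below is what is proved in \cite[Section 5]{gt}, before a general quadratic bound for $r$ is substituted; it is used in this form in \cite{bksw}.

\begin{thm}[Bestvina--Handel, Gadre--Tsai]\label{track}
Suppose $f\in\Mod(S)$ is pseudo-Anosov. There is a train track $\tau\subset S$, which is a cellular graph, and a map $\tau\to\tau$ that is homotopic in $S$ to $f|_\tau$ and takes switches to switches and branches to train paths. The branches are of two kinds, real and infinitesimal. Let $\D$ be the directed graph whose vertices are the real branches, with an arrow from $\beta$ to $\beta'$ when the image of $\beta$ runs over $\beta'$. Then:
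\begin{enumerate}
\item[(i)] The infinitesimal branches are permuted by the map.
\item[(ii)] $\D$ is primitive and has at most $9\abs{\chi(S)}$ vertices.
\item[(iii)] If every vertex of $\D$ is joined to every vertex by a directed walk of length exactly $r$, then $\ell_\C(f)\ge 1/(r+30\abs{\chi(S)})$.
\end{enumerate}
\end{thm}

By (i), a simple closed curve made of infinitesimal branches is preserved up to homotopy by a power of $f$. Since $f$ is pseudo-Anosov, every such curve is inessential.

We first bound $r$ in terms of the feedback sets. Reducing such a bound to the Frobenius problem is a classical device; see \cite{dm}. We use the following theorem of Erd\H{o}s and Graham \cite{eg}. If $n\ge2$ and $0<a_1<\dots<a_n$ are integers with greatest common divisor $1$, then every integer greater than $2a_{n-1}\lfloor a_n/n\rfloor-a_n$ is a nonnegative integer combination of the $a_i$. In particular, this holds for every integer that is at least $2a_n^2/n$.

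\begin{lem}\label{exponent}
Suppose $\D$ is a primitive directed graph with $m$ vertices in which every feedback set has at least $k\ge1$ elements. Then for every integer $r\ge 18m^2/k+2m-2$, every vertex is joined to every vertex by a directed walk of length exactly $r$.
\end{lem}

\begin{proof}
Fix a vertex $v$, and let $U_j$ be the set of endpoints of the walks of length $j$ that start at $v$. If $j\ge m$, then $U_j$ is a feedback set. Indeed, a walk from $v$ can reach any given directed cycle in fewer than $m$ steps and then stay on it. So each of the $m$ sets $U_m,\dots,U_{2m-1}$ has at least $k$ elements, and some vertex $w$ belongs to at least $k$ of these sets. Follow the corresponding walks from $v$ to $w$ by one fixed walk from $w$ to $v$ of length less than $m$. We obtain closed walks at $v$ with $k$ different lengths, all positive and at most $3m$.

Let $A$ be the set of integers from $1$ to $3m$ that are lengths of closed walks at $v$. We have shown that $\abs{A}\ge k$. Also $\abs{A}\ge2$, since a shortest cycle through $v$ may be traversed once or twice. Given a simple directed cycle, of length $s\le m$, choose a closed walk at $v$ that touches it and has length $x\le2m-2$. Both $x$ and $x+s$ lie in $A\cup\{0\}$, so the greatest common divisor of $A$ divides $s$. As $\D$ is primitive, this divisor is $1$.

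By the theorem of Erd\H{o}s and Graham, every integer that is at least $2(3m)^2/k=18m^2/k$ is the length of a closed walk at $v$. Given vertices $u$ and $u'$, take walks from $u$ to $v$ and from $v$ to $u'$, each of length at most $m-1$. Inserting a closed walk at $v$ of the appropriate length gives a walk of length $r$ from $u$ to $u'$.
\end{proof}

\begin{prop}\label{feedback}
Suppose $f$ is pseudo-Anosov, $\D$ is as in Theorem \ref{track}, and $1\le k\le2g$. If every feedback set of $\D$ has at least $k$ elements, then
$$\ell_\C(f)\ge\frac{k}{6024\,g^2}.$$
\end{prop}

\begin{proof}
The number $m$ of vertices of $\D$ is at most $18g$. By Lemma \ref{exponent}, Theorem \ref{track}(iii) applies with an integer $r\le18m^2/k+2m$. Since $k\le2g$, we have
$$r+30\abs{\chi(S)}\ \le\ \frac{5832\,g^2}{k}+36g+60g\ \le\ \frac{6024\,g^2}{k}.\qedhere$$
\end{proof}

\begin{thm}\label{curve-complex}
Suppose $f$ is a pseudo-Anosov mapping class of a closed orientable surface of genus $g\ge3$. If $\ell_\C(f)<1/(3012g)$, then $f$ is a normal generator.
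\end{thm}

\begin{proof}
Let $\tau$ and $\D$ be as in Theorem \ref{track}. By Proposition \ref{feedback} with $k=2g$, the graph $\D$ has a feedback set $E$ with $\abs{E}<2g$.

Order the branches of $\tau$ as follows. The infinitesimal branches come first, and then the branches in $E$. The remaining real branches span a subgraph of $\D$ having no directed cycles. We put them last, ordered so that every arrow between two of them goes from a later branch to an earlier one. Then the image of a real branch $\beta$ not in $E$ runs only over branches that come before $\beta$.

Since $2g-\abs{E}>0$, Lemma \ref{frame} applied to $\tau$ gives a branch $e$ and curves $c_e$ and $d_e$. The curve $c_e$ is essential, because it meets $d_e$ once. So it is not made entirely of infinitesimal branches, and its last branch $e$ is real.

Consider a branch of $c_e$. If it is infinitesimal, then so is its image, which therefore comes before $e$. If it is real, then it is not in $E$ and does not come after $e$, so again its image runs only over branches before $e$. Hence $f(c_e)$ is homotopic to a closed path in the branches before $e$, and this path is disjoint from $d_e$. We have $i(c_e,d_e)=1$ and $i(f(c_e),d_e)=0$, so $f$ is a normal generator by Lemma \ref{criterion}.
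\end{proof}

Combining this with the upper bound of Baik and Shin \cite{bs} for the Torelli group determines the order of the smallest translation length that can occur in a proper normal subgroup.

\begin{cor}
There is a constant $C$ such that, for every $g\ge3$, the infimum of $\ell_\C(f)$ over the pseudo-Anosov elements of all proper normal subgroups of $\Mod(S)$ lies between $1/(3012g)$ and $C/g$.
\end{cor}

Proposition \ref{feedback} has one further consequence. For a pseudo-Anosov class that fixes a $k$--dimensional subspace of homology, Baik, Kim and Wu \cite{bkw} proved a lower bound on $\ell_\C$ of order $1/(g(2g-k+1))$. The bound below is stronger by a factor of order $g$ when $k$ is near $g$.

\begin{cor}
Suppose $f\in\Mod(S)$ is pseudo-Anosov and acts as the identity on a subspace of $H_1(S;\R)$ of dimension $k\ge1$. Then $\ell_\C(f)\ge k/(6024\,g^2)$.
\end{cor}

\begin{proof}
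Let $V$ be the space of real $1$--chains of $\tau$ modulo the infinitesimal branches. It has the real branches as a basis, and the map of Theorem \ref{track} induces a linear map $L$ of $V$. A cycle supported on infinitesimal branches is null-homologous in $S$. Hence $H_1(S;\R)$, with the action of $f$, is a quotient of the $L$--invariant subspace of $V$ formed by the images of the cycles. The dimension of the fixed space of a linear map does not increase on passing to an invariant subspace or to a quotient. So $\ker(L-1)$ has dimension at least $k$.

Suppose $x\in V$ is nonzero and $Lx=x$. Every branch in the support of $x$ receives an arrow of $\D$ from a branch in the support of $x$. So the support contains a directed cycle, and it meets every feedback set $E$. Restriction to the coordinates in $E$ is therefore injective on $\ker(L-1)$, and $\abs{E}\ge k$. Now apply Proposition \ref{feedback}.
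\end{proof}

\begin{thebibliography}{99}

\bibitem{bkw} H. Baik, D. M. Kim and C. Wu, \emph{Minimal asymptotic translation lengths on curve complexes and homology of mapping tori}, arXiv preprint, 2021.

\bibitem{bksw} H. Baik, E. Kin, H. Shin and C. Wu, \emph{Asymptotic translation lengths and normal generation for pseudo-Anosov monodromies of fibered $3$--manifolds}, Algebr. Geom. Topol. \textbf{23} (2023).

\bibitem{bs} H. Baik and H. Shin, \emph{Minimal asymptotic translation lengths of Torelli groups and pure braid groups on the curve graph}, Int. Math. Res. Not. (2020).

\bibitem{bh} M. Bestvina and M. Handel, \emph{Train-tracks for surface homeomorphisms}, Topology \textbf{34} (1995), 109--140.

\bibitem{dm} A. L. Dulmage and N. S. Mendelsohn, \emph{Gaps in the exponent set of primitive matrices}, Illinois J. Math. \textbf{8} (1964), 642--656.

\bibitem{elz} H. Edelsbrunner, D. Letscher and A. Zomorodian, \emph{Topological persistence and simplification}, Discrete Comput. Geom. \textbf{28} (2002), 511--533.

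\bibitem{epp} D. Eppstein, \emph{Dynamic generators of topologically embedded graphs}, Proc. 14th ACM--SIAM Symposium on Discrete Algorithms (2003), 599--608.

\bibitem{eg} P. Erd\H{o}s and R. L. Graham, \emph{On a linear diophantine problem of Frobenius}, Acta Arith. \textbf{21} (1972), 399--408.

\bibitem{flm} B. Farb, C. J. Leininger and D. Margalit, \emph{The lower central series and pseudo-Anosov dilatations}, Amer. J. Math. \textbf{130} (2008), 799--827.

\bibitem{fm} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Math. Ser. 49, Princeton Univ. Press, 2012.

\bibitem{gt} V. Gadre and C.-Y. Tsai, \emph{Minimal pseudo-Anosov translation lengths on the complex of curves}, Geom. Topol. \textbf{15} (2011), 1297--1312.

\bibitem{jr-0eff} W. Jaco and J. H. Rubinstein, \emph{$0$--efficient triangulations of $3$--manifolds}, J. Differential Geom. \textbf{65} (2003), 61--168.

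\bibitem{jr-annular} W. Jaco and J. H. Rubinstein, \emph{Annular-efficient triangulations of $3$--manifolds}, arXiv preprint, 2011.

\bibitem{kr} T. Kobayashi and Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, Contemp. Math. \textbf{560} (2011), 27--42.

\bibitem{km} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018), 2403--2426.

\bibitem{lm} J. Lanier and D. Margalit, \emph{Normal generators for mapping class groups are abundant}, Comment. Math. Helv. \textbf{97} (2022), 1--59.

\bibitem{mat} S. Matveev, \emph{Algorithmic topology and classification of $3$--manifolds}, second edition, Springer, 2007.

\bibitem{pow} J. Powell, \emph{Two theorems on the mapping class group of a surface}, Proc. Amer. Math. Soc. \textbf{68} (1978), 347--350.

\bibitem{sch} S. Schleimer, \emph{Strongly irreducible surface automorphisms}, in Topology and geometry of manifolds, Proc. Sympos. Pure Math. \textbf{71}, Amer. Math. Soc., 2003.

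\bibitem{thu-norm} W. P. Thurston, \emph{A norm for the homology of $3$--manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 99--130.

\end{thebibliography}

\end{document}
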